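\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmABC}{Theorem}
\renewcommand{\thethmABC}{\Alph{thmABC}}
\newtheorem{corABC}[thmABC]{Corollary}
\theoremstyle{definition}
\newtheorem{recollection}[theorem]{Recollection}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\arabic*)},leftmargin=*}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\LL}{\mathbb L}
\newcommand{\MM}{\mathbb M}
\newcommand{\TT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
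\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fg}{\mathfrak g}
\newcommand{\hPi}{\widehat{\Pi}}
\newcommand{\Olog}[1]{\Omega^{#1}_{\log}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PGSp}{PGSp}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\title{Anabelian Geometry of Siegel Modular Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Grothendieck suggested that moduli spaces of polarised abelian varieties are anabelian. Ihara and Nakamura showed that this fails for the \'etale fundamental group. We prove that it holds for the \'etale homotopy type: over a finitely generated field of characteristic zero, a Siegel modular variety is determined by its \'etale homotopy type among all smooth quasi-projective varieties of the same dimension. Over sub-$p$-adic fields we show that the \'etale homotopy type recognises locally symmetric varieties of higher rank.
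\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
{\scriptsize\tableofcontents}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

\subsection{Anabelian geometry beyond curves}

In his letter to Faltings \cite{Gro83}, Grothendieck names four classes of varieties that should be anabelian: hyperbolic curves, successive fibrations by such curves, moduli of curves, and moduli of polarised abelian varieties. For curves this is a theorem of Nakamura, Tamagawa \cite{Tam97} and Mochizuki \cite{SMo99}. Schmidt and Stix \cite{SS16} brought the \'etale homotopy type into the subject and treated subvarieties of products of hyperbolic curves. Recently Carlson \cite{Car26}, building on work of Hoshi \cite{Hos14}, settled the isomorphism conjecture for successive fibrations in every dimension, and Holzschuh, Schmidt and Stix \cite{HSS26} extended Mochizuki's theorem to families over a normal base. All these results in higher dimension are ultimately deduced from the case of curves.

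The last class on Grothendieck's list cannot be reached in this way. In genus $g\ge2$, no finite \'etale cover of a Siegel modular variety has a non-constant map to a hyperbolic curve. Moreover, Ihara and Nakamura \cite{IN97} observed that the fundamental group has too many automorphisms: by the congruence subgroup property its geometric part is open in $\Sp_{2g}(\hat\Z)$, and so has an infinite centre. The section conjecture fails for these moduli spaces as well, see \cite{PVZ16}. We show that the higher homotopy removes all the superfluous automorphisms.

We write $\hPi(X)$ for the profinite \'etale homotopy type of $X$, regarded as a profinite anima as in \cite{HSS26}. For varieties $X$ and $Y$ over a field $k$ there are natural maps
\begin{equation}\label{eq:main}
\Isom_k(Y,X)\xrightarrow{\ \hPi\ }[\hPi(Y),\hPi(X)]^{\simeq}_{\hPi(k)}\xrightarrow{\ \pi_1\ }\Isom^{\mathrm{out}}_{\Gal_k}\bigl(\pi_1(Y),\pi_1(X)\bigr).
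\end{equation}
The middle term consists of the homotopy classes of equivalences over $\hPi(k)=\mathrm B\Gal_k$. The last term consists of the isomorphisms over $\Gal_k$ modulo conjugation by $\pi_1(X_{\bar k})$.

\subsection{The main results}

A \emph{variety} is always smooth, quasi-projective and geometrically connected. Let $\cA_{g,\delta}$ be the moduli stack over $k$ of abelian varieties of dimension $g$ with a polarisation of type $\delta$. A \emph{Siegel modular variety of genus $g$} is a variety with a finite \'etale morphism to some $\cA_{g,\delta}$. The basic example is the moduli space $\cA_g[N]$ of principally polarised abelian varieties with symplectic level $N$ structure, for $N\ge 3$ and $\mu_N\subset k$.

\begin{thmABC}\label{thm:A}
Let $k$ be a finitely generated field of characteristic zero, let $X$ be a Siegel modular variety of genus $g\ge2$ over $k$, and let $Y$ be any variety over $k$ with $\dim Y\le\dim X$. Then for every equivalence $\varphi\colon\hPi(Y)\to\hPi(X)$ over $\hPi(k)$ there is an isomorphism of $k$-varieties
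\[
f\colon Y\xrightarrow{\ \sim\ }X\qquad\text{with}\qquad\pi_1(f)=\pi_1(\varphi).
\]
Moreover, the first map in \eqref{eq:main} is injective.
\end{thmABC}

\begin{remarks}
\begin{enumerate}
\item The fundamental group does not even determine the isomorphism class of $X$. Take $X=\cA_g[15]$, and let $z\in\Sp_{2g}(\hat\Z)$ be the scalar that is $-1$ at the prime $5$ and $1$ elsewhere. It acts on $X$ as a non-trivial involution. For $\epsilon\colon\Gal_k\to\Z/2$, let $X^\epsilon$ be the corresponding twist. Then $\gamma\mapsto z^{\epsilon(\gamma)}\gamma$ is an isomorphism $\pi_1(X)\to\pi_1(X^\epsilon)$ over $\Gal_k$. As $\Aut(X_{\bar k})$ is finite, the $X^\epsilon$ fall into infinitely many isomorphism classes.
\item A condition on $\dim Y$ is necessary, because $X\times\mathbb A^1\to X$ induces an equivalence. For $Y$ of any dimension we still obtain a dominant morphism $f$ with $\pi_1(f)=\pi_1(\varphi)$, see Theorem~\ref{thm:sharp}.
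\item The isomorphism $f$ is unique up to the finite group of automorphisms given by scalars such as $z$, see Proposition~\ref{prop:unique}. This group is trivial for $\cA_g[N]$ with $N$ a prime power. In that case $\varphi\mapsto f$ is a retraction of the first map in \eqref{eq:main}, as in the main theorem of \cite{SS16}. We do not claim that $\varphi$ is homotopic to $\hPi(f)$.
\end{enumerate}
\end{remarks}

The geometric half of the proof works much more generally. We call a variety $X$ over a subfield of $\CC$ \emph{locally symmetric of higher rank} if $X(\CC)\cong\Gamma\backslash D$, where $D$ is a bounded symmetric domain of rank at least $2$ and $\Gamma\subset\Aut(D)$ is a torsion-free irreducible lattice. The quotient need not be compact. Examples are Siegel modular varieties of genus $\ge 2$ and Hilbert modular varieties of dimension $\ge 2$. The following is an arithmetic counterpart of Siu's strong rigidity theorem \cite{Siu80}.

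\begin{thmABC}\label{thm:B}
Let $k\subset\CC$ be a sub-$p$-adic field, and let $X$ be a locally symmetric variety of higher rank over $k$ with universal cover $D$. Let $Y$ be a variety over $k$ with $\dim Y\le\dim X$ such that $\hPi(Y)\simeq\hPi(X)$ over $\hPi(k)$. Then $Y(\CC)\cong\Delta\backslash D$ for a torsion-free lattice $\Delta\subset\Aut(D)$.
\end{thmABC}

We do not know whether Theorem~\ref{thm:A} holds in the generality of Theorem~\ref{thm:B}. Combined with the base change theorem of \cite{HSS26}, it does extend to families. We use the notion of geometric fibration from \cite[Definition~5.5]{HSS26}.

\begin{corABC}\label{cor:C}
Let $k$ and $X$ be as in Theorem~\ref{thm:A}, and let $S$ be a connected normal scheme of finite type over $k$. Let $Y\to S$ be a geometric fibration whose fibres are varieties of dimension $\dim X$. If $\hPi(Y)\simeq\hPi(X\times_kS)$ over $\hPi(S)$, then $Y\cong X\times_kS$ over $S$.
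\end{corABC}

\subsection{Outline of the proof}

An equivalence $\varphi$ provides neither a continuous map $Y(\CC)\to X(\CC)$ nor an isomorphism of the discrete fundamental groups. It does transport local systems from $X$ to $Y$, and it preserves their cohomology with its Galois action. We use this in three stages.

First we construct a period map $q$ from a cover of $Y_\CC$ to a locally symmetric variety. Superrigidity gives a variation of Hodge structure on $Y_\CC$, and the difficulty is to determine its Hodge type. In \S\ref{sec:hodge} we show that the Hodge--Tate weights of a local system are invariants of the homotopy type, and we compare the $p$-adic with the complex Hodge filtration. The period map follows in \S\ref{sec:period}. Superrigidity was used in a similar way on Shimura varieties themselves by Diao, Lan, Liu and Zhu \cite[Theorem~1.5]{DLLZ23}, and Hodge--Tate weights of top forms play a key role in \cite{Car26}.

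In \S\ref{sec:etale} we prove that $q$ is finite \'etale, which gives Theorem~\ref{thm:B}. Certain Hodge--Tate weights are missing from the cohomology of $X$. On $Y$, the same weights compute the cohomology of the logarithmic cotangent complex of $q$, twisted by powers of an ample bundle on the target.

In the Siegel case this yields an abelian scheme over $Y$, see \S\ref{sec:abelian}. Its Tate module is the expected one up to a sign character and a similitude factor. Neither can be detected by the fundamental group, and we remove both in \S\ref{sec:frobenius}. As in \cite{Tam97} and \cite{SS16}, the trace formula shows that $\varphi$ preserves Frobenius classes. The similitude factor is then controlled by the positivity of polarisations and Hilbert reciprocity. This last argument is an elementary instance of the vanishing of Kottwitz's invariant \cite{Kot92}. We conclude in \S\ref{sec:final}.

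\subsection{Notation and conventions}

Base fields have characteristic zero, except for the finite fields in \S\ref{sec:frobenius}. A \emph{sub-$p$-adic} field is a subfield of a finitely generated extension of $\Q_p$. We write $\pi_1$ for the \'etale fundamental group and omit base points. For a variety $T$ over $k$ and $\bar k\subset\CC$, we let $\Delta_T$ be the fundamental group of $T(\CC)$. It is finitely generated, with profinite completion $\pi_1(T_{\bar k})$. The Euler characteristic of $T(\CC)$ is $\chi(T)$. A \emph{good compactification} $\overline T$ is smooth and projective, with boundary a strict normal crossings divisor $\partial$. We abbreviate $\Olog a=\Omega^a_{\overline T}(\log\partial)$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Equivalences of \'etale homotopy types}

In this section we list the properties of an equivalence that we need, and we explain how to pass to a $p$-adic base field.

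\begin{recollection}\label{rec:equiv}
Let $X$ and $Y$ be varieties over $k$, and let $\varphi\colon\hPi(Y)\to\hPi(X)$ be an equivalence over $\hPi(k)$. We fix a representative $\alpha\colon\pi_1(Y)\to\pi_1(X)$ of $\pi_1(\varphi)$, and write $\alpha^*$ for the resulting transport of covers and local systems.
\begin{enumerate}
\item For every extension $k'/k$ we have $\hPi(X_{k'})=\hPi(X)\times_{\hPi(k)}\hPi(k')$, by \cite[Proposition~5.4, Theorem~5.6]{HSS26}. Hence $\varphi$ induces an equivalence over $\hPi(k')$.
\item For every finite \'etale $X'\to X$, the map $\varphi$ lifts to an equivalence $\hPi(\alpha^*X')\to\hPi(X')$, by \cite[Proposition~3.3]{HSS26}.
\item The homotopy type computes cohomology with finite local coefficients. So for every $\Q_\ell$-local system $\LL$ on $X$ there are isomorphisms of $\Gal_k$-modules
\begin{equation}\label{eq:coh}
H^i(X_{\bar k},\LL)\cong H^i(Y_{\bar k},\alpha^*\LL).
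\end{equation}
\end{enumerate}
\end{recollection}

By \emph{passing to a cover} we mean replacing $X$ by a connected finite \'etale cover $X'$, replacing $Y$ by $\alpha^*X'$, and replacing $k$ by their common field of constants.

\begin{lemma}\label{lem:padic}
In the situation of Recollection~\ref{rec:equiv}, assume that $k$ is sub-$p$-adic and fix $\bar k\subset\CC$. Then there are a finite extension $K/\Q_p$, an isomorphism $\bar K\cong\CC$, models of $X_\CC$ and $Y_\CC$ over $K$, and an equivalence between their homotopy types over $\hPi(K)$ which induces $\alpha$ on geometric fundamental groups.
\end{lemma}

\begin{proof}
Choose models $X_0$ and $Y_0$ over a finitely generated subfield $k_0\subset k$. Embed $k$ into the fraction field $L$ of a smooth integral $\Q_p$-algebra $R$. We may assume that $R$ contains a countable ring $R_0$ with fraction field $k_0$. The points of $\Spec R$ over a large finite extension of $\Q_p$ form a non-empty $p$-adic manifold, on which each non-zero element of $R$ has a nowhere dense zero set. By Baire's theorem there is thus a maximal ideal $\mathfrak m$ with $\mathfrak m\cap R_0=0$. Put $K=R/\mathfrak m$.

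The regular local ring $R_{\mathfrak m}$ contains $k_0$ and is dominated by a valuation ring of $L$ with residue field $K$. We extend the valuation to $\bar L\supset\bar k$. Reduction embeds $\bar k_0$ into $\bar K$. As $K$ has characteristic zero, the surjection of the decomposition group onto $\Gal_K$ splits. This gives a homomorphism $\Gal_K\to\Gal_k$ whose composite with $\Gal_k\to\Gal_{k_0}$ is induced by $\bar k_0\subset\bar K$. By Recollection~\ref{rec:equiv}\,(1), the pullback of $\varphi$ along this homomorphism is an equivalence $\hPi(Y_{0,K})\to\hPi(X_{0,K})$. Finally, $\bar k_0$ is countable, so its embedding into $\CC$ extends to an isomorphism $\bar K\cong\CC$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Hodge--Tate weights and Hodge filtrations}\label{sec:hodge}

Until the end of \S\ref{sec:etale}, the field $K$ is finite over $\Q_p$ and we fix an identification $\bar K=\CC$. Every complex variety or coherent sheaf is then defined over a finite extension of $K$, and we enlarge $K$ when needed.

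\subsection{Homotopy invariance of Hodge--Tate weights}

Let $T$ be a variety over $K$ with a good compactification $\overline T$. We call a $\Q_p$-local system on $T$ \emph{admissible} if it is de Rham and has unipotent geometric monodromy along $\partial$. This property is stable under tensor products, duals, subquotients and pullback.

\begin{recollection}[{\cite[Theorems 1.1, 3.2.7, 3.2.12]{DLLZ23}}]\label{rec:RH}
To an admissible local system $\LL$ one associates a vector bundle $\cD(\LL)$ on $\overline T$ of the same rank. It carries an integrable logarithmic connection with nilpotent residues, and a Griffiths transverse filtration $F$ by subbundles. We write $E(\LL)=\bigoplus_jE^j(\LL)$ for the graded bundle and $\theta\colon E^j\to E^{j-1}\otimes\Olog1$ for its Higgs field.
\begin{enumerate}
\item Both $\cD$ and $E$ are exact tensor functors. The filtered connection $\cD(\LL)|_T$ is compatible with pullback and with finite extension of $K$.
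\item The representation $H^i(T_{\bar K},\LL)$ is de Rham, and $D_{\mathrm{dR}}H^i(T_{\bar K},\LL)=H^i_{\mathrm{dR}}(T,\cD(\LL))$. Its $j$-th graded piece is the $i$-th hypercohomology on $\overline T$ of the complex
\[
\mathrm{Hig}^j(\LL)=\bigl[E^j(\LL)\xrightarrow{\theta}E^{j-1}(\LL)\otimes\Olog1\xrightarrow{\theta}E^{j-2}(\LL)\otimes\Olog2\to\cdots\bigr].
\]
\end{enumerate}
\end{recollection}

\begin{proposition}\label{prop:weights}
Let $\varphi\colon\hPi(Y)\to\hPi(X)$ be an equivalence over $\hPi(K)$, and assume $\chi(X)\ne0$. If $\LL$ and $\alpha^*\LL$ are both admissible, then $\rk E^j(\LL)=\rk E^j(\alpha^*\LL)$ for all $j$.
\end{proposition}

\begin{proof}
For an admissible local system $\MM$ on $T$ we define
\[
e_T(\MM)=\sum_{i,j}(-1)^i\dim\bigl(\gr^jD_{\mathrm{dR}}H^i(T_{\bar K},\MM)\bigr)\,t^j
=\sum_{a,j}(-1)^a\chi\bigl(\overline T,E^j(\MM)\otimes\Olog a\bigr)\,t^{a+j}.
\]
This is additive in $\MM$, so we may evaluate it on the Adams operation $\psi^m\MM$, which is an integral polynomial in the exterior powers of $\MM$. Since $E$ is an exact tensor functor, we find
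\[
e_T(\psi^m\MM)=\sum_jt^{mj}P_{\MM,j}(m,t),\qquad
P_{\MM,j}(m,t)=\sum_{a=0}^{\dim T}(-t)^a\chi\bigl(\overline T,\psi^mE^j(\MM)\otimes\Olog a\bigr).
\]
The operation $\psi^m$ multiplies $\mathrm{ch}_i$ by $m^i$. By Hirzebruch--Riemann--Roch, $P_{\MM,j}$ is therefore a polynomial in $m$ and $t$, and
\[
P_{\MM,j}(0,1)=\rk E^j(\MM)\cdot\sum_a(-1)^a\chi(\overline T,\Olog a)=\rk E^j(\MM)\cdot\chi(T).
\]
By \eqref{eq:coh} we have $e_X(\psi^m\LL)=e_Y(\psi^m\alpha^*\LL)$ for all $m\ge1$. For large $m$, different values of $j$ contribute different powers of $t$. Hence $P_{\LL,j}=P_{\alpha^*\LL,j}$. As $\chi(Y)=\chi(X)\ne0$, the ranks agree.
\end{proof}

\subsection{Comparison with the complex Hodge filtration}

By a \emph{variation} we mean a polarisable complex variation of Hodge structure.

\begin{recollection}\label{rec:VHS}
Let $T$ be a complex variety.
\begin{enumerate}
\item Every connected component of $\Hom(\Delta_T,\GL_r(\CC))$ contains the monodromy of a variation \cite[Theorem~10.5]{TMo06}.
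\item An irreducible local system underlies at most one variation, up to a shift of the numbering \cite[Proposition~1.13]{Del87}.
\item If $T$ is a curve and a variation has unipotent local monodromy, its Hodge filtration extends by subbundles to the logarithmic extension with nilpotent residues. If the monodromy is irreducible, the graded logarithmic Higgs bundle is stable of degree zero \cite{Sim90}.
\end{enumerate}
\end{recollection}

\begin{lemma}\label{lem:semistable}
Let $\LL$ be an admissible local system on a curve $C$ over $K$. Then every $\theta$-stable subsheaf of $E(\LL)_{\bar K}$ has degree at most zero.
\end{lemma}

\begin{proof}
We first recall an observation of Petrov \cite[Lemma~7.1]{Pet23}: for admissible $\MM$, a non-zero global section of $E(\MM)$ killed by $\theta$ vanishes nowhere. Indeed, let $\MM^0\subset\MM$ be the maximal geometrically constant subsystem. Then $E(\MM^0)$ is a trivial subbundle of $E(\MM)$ killed by $\theta$. By Recollection~\ref{rec:RH}\,(2) for $i=0$, the space of sections killed by $\theta$ has dimension $\rk\MM^0$. So it consists of the constant sections of $E(\MM^0)$.

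Suppose that $N$ is a $\theta$-stable subsheaf of rank $s$ and positive degree. We may assume that it is defined over $K$. As $\theta$ is nilpotent, it kills $\det N\subset E(\bigwedge^s\LL)$. A high power of $\det N$ has a non-zero section with a zero. This contradicts the observation for the corresponding tensor power of $\bigwedge^s\LL$.
\end{proof}

The next proof is Simpson's uniqueness argument for filtrations with stable associated graded \cite{Sim10}.

\begin{proposition}\label{prop:filtration}
Let $\LL$ be admissible on $T$, and let $\mathcal W$ be a direct summand of the filtered connection $\cD(\LL)|_{T_\CC}$. Assume that the monodromy of $\mathcal W$ is irreducible and underlies a variation, with Hodge filtration $H$. Then $F$ and $H$ agree up to a shift.
\end{proposition}

\begin{proof}
General linear curve sections $C$ of $T_\CC$ cover a dense subset, and $\Delta_C\to\Delta_T$ is surjective. Since the shift is determined by the ranks, we may assume that $T$ is a curve. Both filtrations then extend to the same logarithmic connection on $\overline T$.

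Let $a$ be the largest integer such that $H^j\subset F^{j+a}$ for all $j$. The identity induces a non-zero map of logarithmic Higgs bundles $\gr_H\to\gr_F$ of degree $a$. Its source is stable of degree zero. If it had a kernel, its image would have positive degree, contrary to Lemma~\ref{lem:semistable}. Thus $\rk\gr_H^j\le\rk\gr_F^{j+a}$ for all $j$. The total ranks agree, so equality holds and $H^j=F^{j+a}$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Superrigidity and the period map}\label{sec:period}

In this section and the next, $X$ is a locally symmetric variety of higher rank over $K$, with $X(\CC)=\Gamma\backslash D$ of dimension $n$. We fix a variety $Y$ of any dimension and an equivalence $\varphi\colon\hPi(Y)\to\hPi(X)$ over $\hPi(K)$. Our goal is to construct a period map on a cover of $Y_\CC$.

\begin{recollection}\label{rec:Margulis}
We use the arithmeticity and superrigidity theorems of Margulis \cite[Chapters VII--IX]{Mar91}.
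\begin{enumerate}
\item After passing to a cover, $\Gamma$ is a neat, Zariski dense arithmetic subgroup of a connected adjoint $\Q$-group $G$, and $\Gamma\subset G(\R)^\circ$. The domain $D$ is a $G(\R)^\circ$-conjugacy class of homomorphisms $\mathbb S\to G_\R$ from the Deligne torus. The Lie algebra $\fg$ of $G$ defines the \emph{tautological variation} on $X_\CC$, of types $(-1,1)$, $(0,0)$, $(1,-1)$.
\item For every linear representation of $\Gamma$ in characteristic zero, the Zariski closure of the image has semisimple identity component, of dimension at most $\dim G$.
\end{enumerate}
Moreover, $\chi(X)\ne0$ by the Gauss--Bonnet formula \cite{Har71}.
\end{recollection}

For each prime $\ell$, the inclusion of $\Gamma$ extends to a continuous map $\rho_\ell\colon\pi_1(X_{\bar K})\to G(\Q_\ell)$. We now transfer rigidity from $\Gamma$ to $\Delta_Y$ through the common profinite completion. The method is familiar from the study of profinite rigidity, compare \cite{BMRS20}. Note that the lemma applies in particular to $Y=X$.

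\begin{lemma}\label{lem:rigid}
\begin{enumerate}
\item Recollection~\ref{rec:Margulis}\,\textup{(2)} also holds for complex representations of $\Delta_Y$.
\item Two homomorphisms $\Delta_Y\to G(\CC)$ with Zariski dense image differ by a unique automorphism of $G_\CC$.
\item There are a $\Q$-form $G'$ of $G_\CC$ and a Zariski dense homomorphism $r\colon\Delta_Y\to G'(\Q)$ with image in an arithmetic subgroup. For every $\ell$ there is an isomorphism $G'_{\Q_\ell}\cong G_{\Q_\ell}$ that carries $r$ to $\rho_\ell\circ\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A complex representation of $\Delta_Y$ is defined over a finitely generated subring of $\CC$, and such a ring embeds into $\Z_\ell$ for some $\ell$ by \cite{Cas76}. The resulting $\ell$-adic representation extends to $\hat\Delta_Y\cong\hat\Gamma$. The images of $\Delta_Y$ and $\Gamma$ have the same $\ell$-adic closure, hence the same Zariski closure.

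(2) The Zariski closure of the image in $G\times G$ surjects onto both factors and has dimension at most $\dim G$ by (1). The kernel of either projection is then a finite normal subgroup of the adjoint group $G$, and so it is trivial. Thus the closure is the graph of an automorphism.

(3) The restriction of $\rho_\ell\circ\alpha$ to $\Delta_Y$ is Zariski dense, so there is a Zariski dense $\sigma\colon\Delta_Y\to G(\CC)$. By (2), the traces of $\mathrm{Ad}\circ\sigma$ are fixed by $\Aut(\CC)$, hence rational. By Vinberg's theorem \cite{Vin71}, a Zariski dense subgroup of an adjoint semisimple group can be defined over the field generated by its adjoint traces. This gives $G'$ and $r$. Applying (2) over $\bar\Q_\ell\cong\CC$, we get an isomorphism that carries $r$ to $\rho_\ell\circ\alpha$. By uniqueness it is defined over $\Q_\ell$. So the finitely generated group $r(\Delta_Y)$ is bounded at every prime, and hence lies in an arithmetic subgroup.
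\end{proof}

\begin{lemma}\label{lem:admissible}
After passing to a cover, $\rho_p$ extends to $\pi_1(X)\to G(\Q_p)$, and for every representation $M$ of $G_{\Q_p}$ the associated local systems $M_X$ on $X$ and $M_Y=\alpha^*M_X$ on $Y$ are admissible.
\end{lemma}

\begin{proof}
For $\gamma\in\pi_1(X)$, Lemma~\ref{lem:rigid}\,(2) gives a unique $a_\gamma\in\Aut(G)(\Q_p)$ with $\rho_p(\gamma x\gamma^{-1})=a_\gamma(\rho_p(x))$ for all $x$. The homomorphism $\gamma\mapsto a_\gamma$ extends $\rho_p$. It is continuous, because evaluation on $s$ generators of $\Gamma$ is an immersion $\Aut(G)\to G^s$. After enlarging $K$, it takes values in $\Aut(G)^\circ=G$.

Let $T$ be $X$ or $Y$. Over $\bar\Q_p$, the local system $\fg_T$ is the sum of its simple ideals $\mathfrak h$, and these are geometrically irreducible. By Petrov's theorem \cite[Theorem~1]{Pet23}, a geometrically irreducible local system becomes de Rham after a twist by a character of $\Gal_K$. Hence $\End(\mathfrak h)$ is de Rham, and so is its subsystem $\mathfrak h$. As $\fg$ is a faithful representation, all $M_T$ are de Rham.

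By Grothendieck's monodromy theorem, the monodromy along the boundary is quasi-unipotent. It becomes unipotent once the image of $\rho_p$ lies in a small enough congruence subgroup.
\end{proof}

Let $T$ be $X$ or $Y$. At any point of $T(\CC)$, the fibre of $M\mapsto\cD(M_T)$ is a fibre functor over $\CC$, so it is isomorphic to $M\mapsto M_\CC$. Under such an isomorphism the filtration is split by a cocharacter of $G_\CC$, see \cite[IV.2]{Saa72}. At the base point we obtain a cocharacter $\mu_T$, and a homomorphism $\sigma_T\colon\Delta_T\to G(\CC)$ given by the monodromy of the connection.

\begin{proposition}\label{prop:period}
After passing to a cover, the following holds.
\begin{enumerate}
\item The cocharacters $\mu_X$ and $\mu_Y$ are conjugate under $\Aut(G_\CC)$.
\item The filtered connection of Lie algebras $\cD(\fg_X)|_{X_\CC}$ is that of the tautological variation.
\item There are a bounded symmetric domain $D'\cong D$ for the group $G'$, a neat arithmetic subgroup $\Gamma'\subset G'(\Q)$, and a morphism
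\[
q\colon Y_\CC\longrightarrow X'=\Gamma'\backslash D'
\]
which induces $r$, such that $\cD(\fg_Y)|_{Y_\CC}$ is the pullback of the tautological variation on $X'$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By Proposition~\ref{prop:weights}, the elements $\mu_X(2)$ and $\mu_Y(2)$ have the same trace in every representation defined over $\Q_p$. The Galois group acts on highest weights through diagram automorphisms. So these traces span a space that contains all $\Aut(G_\CC)$-invariant regular functions on $G_\CC$. Such functions separate the orbits of semisimple elements, and a cocharacter is determined by its value at $2$. This proves (1). We prove (2) and (3) together.

\smallskip\noindent\emph{Step 1: $\sigma_T$ has Zariski dense image.}
Its Zariski closure $H$ is reductive by Lemma~\ref{lem:rigid}\,(1). The connections are regular, so Recollection~\ref{rec:RH}\,(2) gives
\[
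\dim M_\CC^H=\dim H^0(T_{\bar K},M_T)=\dim M^G
\]
for all $M$. Hence the affine variety $G_\CC/H$ has only constant functions, and $H=G_\CC$. By Lemma~\ref{lem:rigid}\,(2), we may now identify the local system of Lie algebras underlying $\cD(\fg_T)$ with $\fg'_\CC$, where $\fg'=\mathrm{Lie}(G')$ and $\Delta_T$ acts through $r$. For $T=X$ we take $G'=G$ and let $r$ be the inclusion.

\smallskip\noindent\emph{Step 2: $F$ is the Hodge filtration of a variation.}
All representations of $\Delta_T$ are semisimple by Lemma~\ref{lem:rigid}\,(1). So $H^1(\Delta_T,\End V)=0$ for all $V$, and the conjugacy classes in $\Hom(\Delta_T,\GL_m(\CC))$ are open. They are therefore the connected components. By Recollection~\ref{rec:VHS}\,(1), every representation underlies a variation. The simple ideals of $\fg'_\CC$ are irreducible local systems. They are direct summands for $F$, because $F$ is split by a cocharacter at each point. By Proposition~\ref{prop:filtration}, the filtration $F$ is the Hodge filtration of a variation on each of them. Let $\fg'_\CC=\bigoplus_j H^j$ be the Hodge decomposition of the sum.

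\smallskip\noindent\emph{Step 3: the variation is real.}
The subspaces $\overline{H^{-j}}$ define a second variation on each simple ideal. By Recollection~\ref{rec:VHS}\,(2) it differs from the first by a shift. In both variations the Hodge numbers of a simple ideal are the weight multiplicities of a cocharacter in an adjoint representation, so they are symmetric about zero. The shift thus vanishes. The same argument shows that for $T=X$ we have obtained the tautological variation, which proves (2).

\smallskip\noindent\emph{Step 4: the period map.}
Let $T=Y$. By Step~3 we have $H^j=F^j\cap\overline{F^{-j}}$, so the Hodge decomposition is a grading of Lie algebras. At each point of the universal cover it is therefore given by a homomorphism $h\colon\mathbb S\to G'_\R$. By (1) and (2), only the indices $j=-1,0,1$ occur. The polarisation is invariant under $\Delta_Y$, hence under $G'_\R$, so conjugation by $h(i)$ is a Cartan involution. By \cite[1.1.12--1.1.17]{Del79}, all these $h$ lie in one $G'(\R)^\circ$-conjugacy class $D'$, which is a bounded symmetric domain. Its compact dual is the flag variety of $\mu_Y$, so $D'\cong D$ by (1) and (2).

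After passing to a cover, $r(\Delta_Y)$ lies in a neat arithmetic subgroup $\Gamma'\subset G'(\R)^\circ$. The period map $Y(\CC)\to\Gamma'\backslash D'$ is holomorphic, and hence algebraic by Borel's theorem \cite{Bor72}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The period map is finite \'etale}\label{sec:etale}

We keep the situation of Proposition~\ref{prop:period}. In this section we detect the ramification of $q$ in the cohomology of local systems, and deduce Theorem~\ref{thm:B}.

\begin{recollection}[{\cite[Proposition~3.4]{Mum77}, \cite[\S4]{Har89}}]\label{rec:Mumford}
A neat arithmetic quotient $X'$ of dimension $n$ has a good toroidal compactification $\overline{X}{}'$, which maps to the Baily--Borel compactification $X^*$. The tautological variation has unipotent local monodromy. On its logarithmic extension with nilpotent residues, the Kodaira--Spencer map identifies the dual of $\gr^{-1}$ with $\Olog1$. The line bundle $\Olog n$ is the pullback of an ample line bundle $\omega$ on $X^*$.
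\end{recollection}

We choose a good compactification $\overline Y$ such that $q$ extends to $\bar q\colon\overline Y\to\overline X{}'$, and we write $\varpi\colon\overline Y\to X^*$ for the composite. Consider the complex
\[
\cC=\bigl[\,\bar q^*\Omega^1_{\overline X{}',\log}\xrightarrow{\ d\bar q\ }\Omega^1_{\overline Y,\log}\,\bigr]
\]
in degrees $0$ and $1$. To find it in the cohomology of $Y$, we need suitable representations. Superscripts denote weight spaces for $\mu$, where $\mu$ is either $\mu_X$ or $\mu_Y$. We have $\dim\fg^{-1}=n$, and we put $\lambda=\det\fg^{-1}$.

\begin{lemma}\label{lem:rep}
For every $m\ge2$ there is a representation $M$ of $G_{\Q_p}$ with the following properties for both choices of $\mu$. The lowest weight of $M_\CC$ is $-nm$, the corresponding weight space is $\lambda^{\otimes m}$, and the action of $\fg^{-1}$ gives an isomorphism
\[
M^{-nm+1}\xrightarrow{\ \sim\ }\Hom(\fg^{-1},\lambda^{\otimes m}).
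\]
\end{lemma}

\begin{proof}
Let $M_\CC\subset(\bigwedge^n\fg_\CC)^{\otimes m}$ be spanned by the lines $(a\lambda)^{\otimes m}$ for $a\in\Aut(G_\CC)$. It depends only on the $\Aut(G_\CC)$-orbit of $\mu$. This orbit is Galois stable and is the same for both choices of $\mu$. So $M_\CC$ descends to a representation $M$ over $\Q_p$, independent of the choice.

The line $a\lambda$ is stable under a parabolic subgroup. It therefore generates an irreducible representation $N_a\subset\bigwedge^n\fg_\CC$, and $(a\lambda)^{\otimes m}$ generates the $m$-th Cartan power of $N_a$. The lowest weight in $\bigwedge^n\fg_\CC$ is $-n$, with weight space $\lambda$. If $N_a\ne N_1$, the weights of $N_a^{\otimes m}$ are thus at least $-nm+m\ge-nm+2$. So only the Cartan power of $N_1$ contributes to the two lowest weights. It equals $\mathrm{Sym}(\fg^1)\cdot\lambda^{\otimes m}$, and hence $\fg^1\otimes\lambda^{\otimes m}\to M^{-nm+1}$ is surjective.

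For $x\in\fg^{-1}$ and $y\in\fg^1$, the product $xy$ acts on $\lambda^{\otimes m}$ by the scalar $m\tr([x,y]\mid\fg^{-1})=\frac m2\kappa(x,y)$, where $\kappa$ is the Killing form. So the composite $\fg^1\otimes\lambda^{\otimes m}\to M^{-nm+1}\to\Hom(\fg^{-1},\lambda^{\otimes m})$ is bijective, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:vanishing}
We have $R\varpi_*\cC=0$. If $\dim Y=n$, then also $R\varpi_*(\cC(-\partial))=0$.
\end{proposition}

\begin{proof}
\'Etale locally on $\overline Y_\CC$, the exact tensor functor $M\mapsto E(M_Y)$ is isomorphic to $M\mapsto M\otimes\cO$ with the grading of $\mu_Y$. The Higgs field is a tensor derivation of degree $-1$, so it is the action of a section of $E^{-1}(\fg_Y)\otimes\Olog1$. By Proposition~\ref{prop:period}\,(3) and Recollection~\ref{rec:Mumford}, the dual of $E^{-1}(\fg_Y)$ is $\bar q^*\Olog1$, and this section is $d\bar q$. For $M$ as in Lemma~\ref{lem:rep} we conclude
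\begin{equation}\label{eq:hig}
\mathrm{Hig}^{-nm+1}(M_Y)\cong\cC\otimes\varpi^*\omega^{-m}.
\end{equation}
By Proposition~\ref{prop:period}\,(2), the same computation applies to a toroidal compactification of $X$, with the identity in place of $\bar q$. Thus $\mathrm{Hig}^{-nm+1}(M_X)$ is acyclic. By Recollection~\ref{rec:RH}\,(2) and \eqref{eq:coh}, the hypercohomology of \eqref{eq:hig} vanishes. In other words,
\[
R\Gamma(X^*,R\varpi_*\cC\otimes\omega^{-m})=0\qquad\text{for all }m\ge2.
\]
Embed $X^*$ into $\mathbb P^N$ by a power of $\omega$. Any $N+1$ consecutive powers of $\cO(1)$ generate the derived category of $\mathbb P^N$, so $R\varpi_*\cC=0$.

If $T$ has dimension $n$, the Serre dual of $\Olog a$ is $\Olog{n-a}(-\partial)$. So the Serre dual of $\mathrm{Hig}^{-nm+1}(M_T)(-\partial)$ is $\mathrm{Hig}^{nm+n-1}(M_T^\vee)$, up to a shift. The latter complex is acyclic for $T=X$. By \eqref{eq:coh} it has no hypercohomology for $T=Y$, and we conclude as before.
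\end{proof}

\begin{theorem}\label{thm:etale}
The period map $q\colon Y_\CC\to X'$ is dominant. If $\dim Y\le n$, it is finite \'etale.
\end{theorem}

\begin{proof}
Let $Y^+=\varpi^{-1}(X')$, and let $u\colon Y^+\to X'$ be the proper morphism extending $q$. Over $X'$, Proposition~\ref{prop:vanishing} says that $du$ induces isomorphisms
\begin{equation}\label{eq:iso1}
R^iu_*\cO\otimes\Omega^1_{X'}\xrightarrow{\ \sim\ }R^iu_*\Olog1\qquad(i\ge0).
\end{equation}

\smallskip\noindent\emph{Step 1: $q$ is dominant.}
By \eqref{eq:iso1} for $i=0$, the exterior derivative defines a connection on the coherent sheaf $u_*\cO$. A coherent sheaf with a connection is locally free. Hence $u$ is surjective. From now on we assume $\dim Y\le n$, so that $\dim Y=n$.

\smallskip\noindent\emph{Step 2: $q$ is proper.}
Let $\mathcal I=u_*\cO(-\partial)$, an ideal of $u_*\cO$. The derivative maps $\cO(-\partial)$ into $\Olog1(-\partial)$, and $u_*(\Olog1(-\partial))=\mathcal I\otimes\Omega^1_{X'}$ by the second part of Proposition~\ref{prop:vanishing}. So $\mathcal I$ is stable under the connection, and $u_*\cO/\mathcal I$ is locally free. It is supported on the image of $\partial\cap Y^+$, which has dimension less than $n$. Hence $1\in\mathcal I$. This means that $\partial\cap Y^+$ is empty, that is, $u=q$.

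\smallskip\noindent\emph{Step 3: $q$ is finite.}
Suppose that there is a non-constant map from a smooth projective curve $C$ to a fibre of $q$. Let $V\subset X'$ be an affine neighbourhood of the image point. By \eqref{eq:iso1} for $i=1$, the map
\[
H^1(q^{-1}V,q^*\Omega^1_{X'})\longrightarrow H^1(q^{-1}V,\Omega^1_Y)
\]
is surjective. Its composite with the pullback to $H^1(C,\Omega^1_C)$ is zero. So the first Chern class of an ample line bundle on $Y$ vanishes on $C$, which is absurd.

As $q$ is finite, \eqref{eq:iso1} for $i=0$ shows that $dq$ is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Lemma~\ref{lem:padic} we may assume that $k=K$. By Theorem~\ref{thm:etale}, a finite \'etale cover of $Y_\CC$ is finite \'etale over $\Gamma'\backslash D'$. So the universal cover of $Y(\CC)$ is $D'\cong D$, and $\Delta_Y$ acts on it freely and as a lattice.
\end{proof}

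%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Reconstructing the abelian scheme}\label{sec:abelian}

For the rest of the paper, $k$ is finitely generated over $\Q$, and we fix $\bar k\subset\CC$. Let $X\to\cA=\cA_{g,\delta}$ be a Siegel modular variety of genus $g\ge2$, with universal polarised abelian scheme $A$. Then $X$ is locally symmetric of higher rank, with $G=\PGSp_{2g}$ and $D$ the Siegel upper half space. Let $Y$ be a variety of any dimension, and let $\varphi\colon\hPi(Y)\to\hPi(X)$ be an equivalence over $\hPi(k)$.

For a polarised abelian scheme $B$ we write $T(B)=\prod_\ell T_\ell(B)$, and we let $e$ denote the Weil pairing with values in $\hat\Z(1)$. An isomorphism $w$ between sheaves with such pairings has \emph{multiplier} $\nu$ if $e(wx,wy)=\nu\, e(x,y)$. It is \emph{symplectic} if $\nu=1$. We put
\[
\TT=\prod_\ell\TT_\ell=\alpha^*T(A),\qquad Z=\prod_\ell\{\pm1\}\subset\hat\Z^\times .
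\]
Our aim is to realise $\TT$, with its pairing, as the Tate module of an abelian scheme over $Y$. In this section we achieve this up to two ambiguities.

\begin{lemma}\label{lem:hom}
Let $B_1$ and $B_2$ be polarised abelian schemes with absolutely irreducible monodromy over a variety over $\bar k$. Every symplectic isomorphism $v\colon T(B_1)\to T(B_2)$ has the form $z\cdot T(u)$, with $z\in Z$ and $u$ an isomorphism of polarised abelian schemes.
\end{lemma}

\begin{proof}
The homomorphisms between the rational Betti local systems form a space of dimension one. By the theorem of the fixed part it is a Hodge structure of weight zero, so it has type $(0,0)$. It is therefore spanned by a homomorphism $u_0\colon B_1\to B_2$, see \cite[4.1.2, 4.4.3]{Del71}. Invariant alternating forms are unique up to a scalar, so $u_0$ has a multiplier $c\in\Q^\times$. For each $\ell$ we have $v_\ell=b_\ell u_0$ with $b_\ell\in\Q_\ell$ and $b_\ell^2c=1$. Thus $c$ is a square in every $\Q_\ell$, and hence in $\Q$. So all $b_\ell$ are rational and agree up to sign. We take $u=b_2u_0$.
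\end{proof}

\begin{proposition}\label{prop:B}
There are a polarised abelian scheme $B$ over $Y$, a character $\epsilon=(\epsilon_\ell)_\ell\colon\pi_1(Y)\to Z$ with $\epsilon_2=1$, and an isomorphism
\[
w\colon\TT\otimes\epsilon\xrightarrow{\ \sim\ }T(B)
\]
with multiplier $\nu\in\hat\Z^\times$. The period map of $B$ on the universal cover of $Y(\CC)$ is generically submersive, and it is an isomorphism if $\dim Y\le\dim X$.
\end{proposition}

\begin{proof}
\emph{Step 1: an abelian scheme on a cover.}
We apply Lemma~\ref{lem:padic} and Proposition~\ref{prop:period}. The form $G'$ of $\PGSp_{2g}$ is the automorphism group of a central simple $\Q$-algebra with symplectic involution. By Lemma~\ref{lem:rigid}\,(3), this algebra is split at every finite prime. So it is split, and $G'\cong\PGSp_{2g}$. After conjugating by a rational similitude, $D'$ is the Siegel upper half space. On a further cover, $r$ lifts to a torsion-free subgroup of finite index in $\Sp_{2g}(\Z)$. The period map then gives a polarised abelian scheme $B'$ on a connected finite \'etale cover of $Y_\CC$. By Theorem~\ref{thm:etale} its period map has the asserted properties.

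By Lemma~\ref{lem:rigid}\,(3), the local systems $\TT_\ell\otimes\Q$ and $T_\ell(B')\otimes\Q$ are projectively isomorphic. Both are symplectic, so they differ by a quadratic character. The fundamental group is finitely generated, so one further cover kills these characters for all $\ell$. This cover comes from a cover $W\to Y_{\bar k}$.

We spread $B'$ out over $W\times S$, where $S$ is a variety over $\bar k$, and specialise to a $\bar k$-point of $S$. This does not change the monodromy. By Recollection~\ref{rec:VHS}\,(2), it does not change the period map either. We may thus assume that $B'$ is defined over $W$. We have isomorphisms $w_\ell\colon\TT_\ell\otimes\Q\to T_\ell(B')\otimes\Q$ over $W$, which are unique up to scalars.

\smallskip\noindent\emph{Step 2: lattices.}
For almost all $\ell$, the monodromy of $\TT_\ell$ over $W$ is all of $\Sp_{2g}(\Z_\ell)$, and stable lattices are unique up to a scalar. After rescaling the $w_\ell$ and changing $B'$ by an isogeny, we obtain an isomorphism $w\colon\TT\to T(B')$ over $W$. Its multiplier is a finite id\`ele, that is, an element of $\Q_{>0}\times\hat\Z^\times$. We rescale the polarisation by a positive rational number so that the multiplier $\nu$ lies in $\hat\Z^\times$. The result is still a polarisation, because its Weil pairing is integral.

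\smallskip\noindent\emph{Step 3: descent.}
Enlarging $W$, we may assume that $W=Y'\otimes_{k'}\bar k$, where $Y'\to Y$ is a connected Galois cover with field of constants $k'$, and that $B'$ is defined over $Y'$. The group $\pi_1(Y')$ multiplies each $w_\ell$ by a character. This character has trivial square, since both pairings take values in $\Z_\ell(1)$. After enlarging $k'$, the isomorphism $w_2$ is thus defined over $Y'$.

Let $\gamma\in\Gal(Y'/Y)$, and lift it to an automorphism of $W$ over $Y$. Then $\gamma^*w\colon\TT\to T(\gamma^*B')$ also has multiplier $\nu$, so $w\circ(\gamma^*w)^{-1}$ is symplectic. By Lemma~\ref{lem:hom}, there is an isomorphism of polarised abelian schemes $u_\gamma\colon\gamma^*B'\to B'$ over $W$ with
\[
T_2(u_\gamma)=w_2\circ(\gamma^*w_2)^{-1}.
\]
The functor $T_2$ is faithful. Hence the $u_\gamma$ are defined over $Y'$ and satisfy the cocycle condition. So $B'$ descends to a polarised abelian scheme $B$ over $Y$, and $w_2$ descends with it. As above, $\pi_1(Y)$ multiplies $w_\ell$ by a character $\epsilon_\ell$ with $\epsilon_\ell^2=1$.
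\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Frobenius classes and reciprocity}\label{sec:frobenius}

We now show that $\epsilon$ is trivial and that $\nu$ is a square. Choose a smooth $\Z$-algebra $R$ with fraction field $k$ such that $X$ and $Y$ extend to $R$-schemes $\cX$ and $\cY$ which are complements of relative normal crossings divisors in smooth proper $R$-schemes. We may assume that $A$ and $B$ extend to polarised abelian schemes on these models.

\begin{lemma}\label{lem:points}
Let $R\to\F$ be a homomorphism to a finite field, with kernel $\mathfrak m$. Let $\Sigma$ be a non-empty set of primes invertible in $\F$, and assume that $\TT_\Sigma=\prod_{\ell\in\Sigma}\TT_\ell$ extends to a lisse sheaf on $\cY\otimes_RR_{\mathfrak m}$. Then the two families
\[
\bigl(T_\Sigma(A_x)\bigr)_{x\in\cX(\F)}\qquad\text{and}\qquad\bigl(\TT_{\Sigma,y}\bigr)_{y\in\cY(\F)}
\]
contain the same $\Gal_\F$-modules up to symplectic isomorphism.
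\end{lemma}

\begin{proof}
Let $R'$ be the finite \'etale extension with residue field $\F$ of the henselisation of $R_{\mathfrak m}$, and let $k'$ be its fraction field. Let $N$ be a member of either family. We regard it as a lisse sheaf with a pairing on $\Spec R'$. For a product $m$ of primes in $\Sigma$, consider the finite \'etale covers
\[
\cX_m=\underline{\Isom}(N/m,A[m])\to\cX_{R'},\qquad\cY_m=\underline{\Isom}(N/m,\TT/m)\to\cY_{R'}
\]
that classify symplectic isomorphisms. Their generic fibres correspond under $\alpha$. By Recollection~\ref{rec:equiv}, the geometric generic fibres have isomorphic $\ell$-adic cohomology as $\Gal_{k'}$-modules, for $\ell\in\Sigma$.

The generic points of the boundary have characteristic zero, so both covers are tame \cite[XIII, \S2]{SGA1}. The cohomology of their fibres is therefore locally constant on $\Spec R'$, see \cite[Th.\ finitude, Appendice]{SGA4h}. The trace formula and Poincar\'e duality give
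\[
|\F|^{-\dim X}\,|\cX_m(\F)|=|\F|^{-\dim Y}\,|\cY_m(\F)|.
\]
One side is non-zero by the choice of $N$, and hence so is the other. So for every $m$, some member of the other family is isomorphic to $N$ modulo $m$. As that family is finite, one member works for all $m$. An inverse limit of non-empty finite sets is non-empty, so this member is isomorphic to $N$.
\end{proof}

\begin{proposition}\label{prop:eps}
The character $\epsilon$ is trivial.
\end{proposition}

\begin{proof}
Fix $\ell$. After localising $R$, we may assume that $2\ell$ is invertible and that $\epsilon_\ell$ is unramified on $\cY$. Let $y$ be a closed point of $\cY$ with Frobenius element $F_y$, and let $b_y\in\Z$ be the trace of Frobenius of $B_y$. The traces of $F_y$ on $\TT_2$ and $\TT_\ell$ are $b_y$ and $\epsilon_\ell(F_y)b_y$. By Lemma~\ref{lem:points} with $\Sigma=\{2,\ell\}$, both equal the trace of Frobenius of one abelian variety $A_x$. Thus $b_y=0$ whenever $\epsilon_\ell(F_y)=-1$.

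If $\epsilon_\ell\ne1$, Chebotarev's theorem shows that the character of $T_\ell(B)$ vanishes on a coset of $\ker\epsilon_\ell$. But $\ker\epsilon_\ell$ acts absolutely irreducibly, so this coset spans $\End(T_\ell(B)\otimes\Q)$. This is a contradiction.
\end{proof}

\begin{proposition}\label{prop:nu}
The multiplier $\nu$ is a square in $\hat\Z^\times$.
\end{proposition}

\begin{proof}
The quadratic characters of $\hat\Z^\times$ are generated by the odd ones. In terms of Hilbert symbols, we therefore have to show
\begin{equation}\label{eq:hilbert}
\prod_\ell(\nu_\ell,d)_\ell=1
\end{equation}
for every imaginary quadratic field $L=\Q(\sqrt d)$.

Let $C$ and $C'$ be elliptic curves over $\bar k$ with complex multiplication by $L$ and by a second field $L'\ne L$. The product $C\times C'^{\,g-1}$ has a polarisation of type $\delta$, so it is the fibre of $A$ at some point of $X(\bar k)$. We spread these data out over a finitely generated extension of $R$ and reduce at a closed point whose characteristic $p$ splits in $L$ and $L'$. We obtain a finite field $\F$ and a point $x\in\cX(\F)$ with $A_x=C_0\times C_0'^{\,g-1}$. Here $C_0$ and $C_0'$ are ordinary, and their Frobenius endomorphisms generate $L$ and $L'$.

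Let $\Sigma$ be the set of all primes different from $p$. By Proposition~\ref{prop:eps}, the sheaf $\TT_\Sigma\cong T_\Sigma(B)$ extends as required in Lemma~\ref{lem:points}. So there are a point $y\in\cY(\F)$ and a Frobenius equivariant isomorphism
\[
v\colon T_\Sigma(A_x)\xrightarrow{\ \sim\ }\TT_{\Sigma,y}\xrightarrow{\ w\ }T_\Sigma(B_y)
\]
with multiplier $(\nu_\ell)_{\ell\ne p}$. Let $i\colon C_0\to A_x$ be the inclusion. By Tate's theorem \cite{Tat66} there is a non-zero homomorphism $j\colon C_0\to B_y$. The polarisations of $A_x$ and $B_y$ pull back along $i$ and $j$ to $c$ and $c'$ times the principal polarisation of $C_0$, where $c$ and $c'$ are \emph{positive} integers.

Let $\ell\ne p$. In the rational Tate modules of $A_x$ and $B_y$, the images of $i$ and $j$ are the kernels of $P(\mathrm{Frob})$, where $P$ is the characteristic polynomial of Frobenius on $C_0$. This is because $L'\ne L$. Hence $v\circ i=j\circ a_\ell$ for an automorphism $a_\ell$ of $T_\ell(C_0)\otimes\Q$ that commutes with Frobenius. So $a_\ell\in(L\otimes\Q_\ell)^\times$, and its determinant is its norm. Comparing pairings, we find
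\[
\nu_\ell\,c=c'\,N_{L/\Q}(a_\ell),\qquad\text{and hence}\qquad(\nu_\ell,d)_\ell=(c'/c,d)_\ell .
\]
The second equality also holds for $\ell=p$, where $d$ is a square. Finally $(c'/c,d)_\infty=1$ because $c'/c>0$. Hilbert reciprocity now gives \eqref{eq:hilbert}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Rigidity of Siegel modular varieties}\label{sec:final}

We can now prove the refined form of Theorem~\ref{thm:A}. Let $\Lambda$ be a lattice with an alternating form of type $\delta$, so that $\cA(\CC)$ has fundamental group $\Sp(\Lambda)$. As $g\ge2$, the congruence subgroup property \cite{BMS67} and strong approximation give
\[
\pi_1(\cA_{\bar k})=\Sp(\Lambda\otimes\hat\Z).
\]
So the \'etale paths in $\cA_{\bar k}$ between two points are the symplectic isomorphisms between their Tate modules. The centraliser of any open subgroup of $\pi_1(\cA_{\bar k})$ is $Z$.

\begin{theorem}\label{thm:sharp}
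Let $k$ be finitely generated over $\Q$, let $X$ be a Siegel modular variety of genus $g\ge2$ over $k$, and let $Y$ be any variety over $k$. For every equivalence $\varphi\colon\hPi(Y)\to\hPi(X)$ over $\hPi(k)$ there is a dominant $k$-morphism $f\colon Y\to X$ with $\pi_1(f)=\pi_1(\varphi)$, which is an isomorphism if $\dim Y\le\dim X$.
\end{theorem}

\begin{proof}
By Propositions \ref{prop:eps} and~\ref{prop:nu}, we can rescale $w$ by an element of $\hat\Z^\times$ to a symplectic isomorphism $\TT\to T(B)$ over $Y$. In particular the polarisation of $B$ has type $\delta$, and $B$ defines a morphism $b\colon Y\to\cA$.

Write $a\colon X\to\cA$ for the given cover, and let $x\in X(\bar k)$ and $y\in Y(\bar k)$ be the base points. The stalk of $w$ is a path in $\cA_{\bar k}$ from $a(x)$ to $b(y)$. An element of $\pi_1(\cA)$ is determined by its action on the Tate module and its image in $\Gal_k$. So this path identifies $\pi_1(a)\circ\alpha$ with $\pi_1(b)$. Lift it to a path in $X_{\bar k}$ that starts at $x$. Its end point lies over $b(y)$ and is fixed by $\pi_1(Y)$. It therefore defines a lift $f\colon Y\to X$ of $b$, and the lifted path identifies $\alpha$ with $\pi_1(f)$.

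On universal covers, $f$ is the period map of $B$. By Proposition~\ref{prop:B}, the morphism $f$ is dominant, and it is finite \'etale if $\dim Y\le\dim X$. In that case it is an isomorphism, since $\pi_1(f)$ is surjective.
\end{proof}

The group $Z$ acts on $X_{\bar k}$ by deck transformations over $\cA_{\bar k}$, and $-1\in Z$ acts trivially on the variety $X_{\bar k}$. On $\cA_g[N]$ with $N$ a prime power, all of $Z$ thus acts trivially.

\begin{proposition}\label{prop:unique}
Let $s$ be an automorphism of $X_{\bar k}$ over $\bar k$.
\begin{enumerate}
\item If $s$ induces an inner automorphism of $\pi_1(X_{\bar k})$, then $s$ is given by an element of $Z$.
\item If $\hPi(s)$ is homotopic to the identity, then $s$ is the identity.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The sheaves $T(s^*A)$ and $T(A)$ are symplectically isomorphic, so $s^*A\cong A$ by Lemma~\ref{lem:hom}. Hence $s$ is a deck transformation over $\cA_{\bar k}$. It is given by an element of the normaliser of $\pi_1(X_{\bar k})$ that acts by an inner automorphism. Such an element lies in $Z\cdot\pi_1(X_{\bar k})$.

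(2) Choose $N$ divisible by $3$ such that the connected cover $X_N$ of $\cA_{\bar k}$ of full level $N$ dominates $X_{\bar k}$. The homotopy lifts to this cover. So $s$ has a lift $s_N$ to $X_N$ with $\hPi(s_N)$ homotopic to the identity. By (1), it is given by some $z\in Z$ and has finite order. Its Lefschetz number is $\chi(X_N)\ne0$, so it has a fixed point. Thus some polarised abelian variety has an automorphism that acts as $z$ on its $N$-torsion. This automorphism is $\pm1$ on the $3$-torsion, so it equals $\pm1$. Hence $z\equiv\pm1\pmod N$, and $s_N$ is the identity.
\end{proof}

Theorem~\ref{thm:A} follows from Theorem~\ref{thm:sharp} and Proposition~\ref{prop:unique}\,(2).

\begin{proof}[Proof of Corollary~\ref{cor:C}]
Let $\TT$ be the sheaf on $Y$ obtained by transporting $T(A)$ along the given equivalence. By \cite[Proposition~5.4, Theorem~5.6]{HSS26}, the equivalence restricts to the fibre over every point of $S$. At the generic point $\eta$, Theorem~\ref{thm:A} gives $f_\eta\colon Y_\eta\to X$ with $T(f_\eta^*A)\cong\TT|_{Y_\eta}$ symplectically.

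Over a normal base in characteristic zero, an abelian scheme extends if its Tate module does \cite[\S4]{Gro66}. So $f_\eta^*A$ extends to $Y$, together with its polarisation. As $X\to\cA$ is finite and $Y$ is normal, $f_\eta$ extends to $f\colon Y\to X$, and $T(f^*A)\cong\TT$ symplectically.

Let $t\in S$. Theorem~\ref{thm:A} gives an isomorphism $f'\colon Y_t\to X_t$ with $T(f'^*A)\cong\TT|_{Y_t}$ symplectically. By Lemma~\ref{lem:hom}, the maps $f_t$ and $f'$ have geometrically isomorphic composites with $X\to\cA$. So $f_t$ is geometrically a map between connected finite \'etale covers of $\cA$ of the same degree, and hence an isomorphism. Thus $Y\to X\times_kS$ is a fibrewise isomorphism of smooth $S$-schemes, and therefore an isomorphism.
\end{proof}

\end{document}
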